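\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

\title[Extremal sections on vector bundles]
{Sharp Moser--Trudinger--Adams inequalities on vector bundles and their extremal sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a differential operator of order $m<n$ with injective symbol, acting between vector bundles over a closed $n$-manifold. We determine the best constant in the exponential inequality under the constraint $\|D\sigma\|_{n/m}=1$, prove the inequality at that constant, and show that the supremum is always attained. This applies to every connection in every dimension. The same proof gives extremal functions for Adams' inequality on bounded Lipschitz domains of $\R^n$ for all $1\le m<n$.
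\end{abstract}

\maketitle

\section{\bf Introduction and main results}

Let $(E,h)$ be a vector bundle over a closed surface $(M,g)$, with a connection $\nabla$ that need not preserve $h$. Li, Liu and Yang \cite{LLY} proved that
\begin{equation}\label{LLY}
\sup\Big\{\int_M e^{4\pi|\sigma|^2}dV_g:\ \|\nabla\sigma\|_2=1,\ \sigma\perp\ker\nabla\Big\}<\infty ,
\end{equation}
and that $4\pi$ cannot be increased. They also estimated the supremum when the subcritical maximizers blow up. Their paper does not decide whether the supremum is attained, and it leaves higher dimensions for later work.

For functions, the inequality of Trudinger \cite{T} and Moser \cite{M} was extended to $W_0^{m,n/m}$, $m<n$, by Adams \cite{A}, and to closed manifolds by Fontana \cite{Fo}. Fontana and Morpurgo \cite{FM} obtained sharp inequalities for general scalar elliptic operators and for some vector-valued ones. Shafrir and Spector \cite{SS} treated the full gradient of order $m$.

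Less is known about extremals. For $m=1$ they exist by the work of Carleson and Chang \cite{CC}, Flucher \cite{Fl}, Lin \cite{Lin} and Li \cite{L1,L2}. In the Hilbert case $n=2m$ they were found by Li and Ndiaye \cite{LN} and Lu and Yang \cite{LuY} for $n=4$, and by DelaTorre and Mancini \cite{DM} on smooth domains of $\R^{2m}$. Chen and Deng \cite{CD} recently found the exact concentration level on such domains and proved compactness of maximizing sequences. For $m\geq2$ and $n\ne2m$, the only existence result we know is that of de Oliveira and Macedo \cite{OM}, for $m=2$ and Navier conditions on balls of large dimension. We also recall work of J.~Yang and Y.~Yang on extremal sections over closed surfaces. We have not been able to check its hypotheses, and we claim no priority for attainment in \eqref{LLY} itself.

Here we prove the sharp inequality and the existence of extremals for all dimensions, all orders $m<n$ and all elliptic operators. Let $(M,g)$ be closed and connected, of dimension $n\ge2$. Let $E,F$ be smooth real vector bundles with metrics; complex bundles are regarded as real ones. Let $D:C^\infty(M,E)\to C^\infty(M,F)$ be a linear differential operator of order $m$ with smooth coefficients. We call $D$ \emph{elliptic} if its principal symbol is injective at every nonzero covector. Throughout,
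\[
1\le m<n,\qquad p=\frac nm,\qquad q=\frac n{n-m}.
\]
The space $H_0=\ker D$ is finite dimensional and consists of smooth sections. We put
\[
H_1=\Big\{\sigma\in W^{m,p}(M,E):\int_M\lan\sigma,\zeta\ran dV_g=0\ \text{ for all }\zeta\in H_0\Big\}.
\]
Let $D_x$ be the principal part of $D$ frozen at $x$. It acts on maps $T_xM\to E_x$. With $S_x$ the unit sphere of $T_xM$, define
\begin{equation}\label{beta}
\beta(D)=n\,\inf\ \Big\|D_x\Big(-\xi\log|y|+\phi\big(y/|y|\big)\Big)\Big\|_{L^p(S_x)}^{q},
\end{equation}
the infimum being over $x\in M$, unit vectors $\xi\in E_x$ and $\phi\in W^{m,p}(S_x,E_x)$.

\begin{theorem}\label{main}
Let $D$ be elliptic and $\cH=\{\sigma\in H_1:\|D\sigma\|_p=1\}$. Then $\beta(D)>0$, and
\[
\sup_{\sigma\in\cH}\int_M e^{\alpha|\sigma|^q}dV_g<\infty
\quad\text{if and only if}\quad \alpha\le\beta(D).
\]
For $\alpha=\beta(D)$, every maximizing sequence has a subsequence that converges in $W^{m,p}(M,E)$. In particular the supremum is attained.
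\end{theorem}

The constant is explicit for the usual geometric operators. Write $\omega=|S^{n-1}|$, and let
\[
\beta(n,m)=\frac n\omega\left(\frac{\pi^{n/2}2^m\,\Gamma(\lceil m/2\rceil)}{\Gamma(n/2-\lfloor m/2\rfloor)}\right)^{q}
\]
be Adams' constant, so that $\beta(n,1)=n\omega^{1/(n-1)}$.

\begin{corollary}\label{conn}
Let $\nabla$ be any connection on $E$. Put $D_m=(\nabla^*\nabla)^{m/2}$ for even $m$ and $D_m=\nabla(\nabla^*\nabla)^{(m-1)/2}$ for odd $m$. Then Theorem \ref{main} holds with $\beta(D_m)=\beta(n,m)$. In particular, for every $n\geq2$,
\[
\sup\Big\{\int_M e^{n\omega^{1/(n-1)}|\sigma|^{n/(n-1)}}dV_g:\ \|\nabla\sigma\|_n=1,\ \sigma\perp\ker\nabla\Big\}
\]
is finite and attained, and the constant in the exponent is sharp.
\end{corollary}

The subcritical maximizers of \cite{LLY} form a maximizing sequence for \eqref{LLY}. So the blow-up studied there never occurs.

\begin{corollary}\label{dirac}
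Suppose that $m=1$ and $D_x=\sum a_i\partial_i$, where $|\sum\theta_ia_i\xi|=|\theta||\xi|$ for all $x,\theta,\xi$. Then Theorem \ref{main} holds with $\beta(D)=n\omega^{1/(n-1)}$.
\end{corollary}

This covers Dirac operators and $d+d^*$ on forms. It also covers $D\sigma=(\nabla\sigma,\sigma)$, which for $n=2$ gives the norm in \cite[Theorem 1.4]{LLY}. There is a version with boundary conditions as well.

\begin{theorem}\label{dir}
Let $D$ be elliptic and let $\Omega\subset M$ be a Lipschitz domain. Assume that no nonzero element of $H_0$ vanishes on $M\setminus\overline\Omega$. Then Theorem \ref{main} holds with $W_0^{m,p}(\Omega,E)$ in place of $H_1$, with integration over $\Omega$, and with $x\in\Omega$ in \eqref{beta}.

In particular, for every bounded Lipschitz domain $\Omega\subset\R^n$ and all $1\le m<n$, the supremum in Adams' inequality,
\[
\sup\Big\{\int_\Omega e^{\beta(n,m)|u|^{n/(n-m)}}dx:\ u\in W_0^{m,n/m}(\Omega),\ \|D_mu\|_{n/m}\le1\Big\},
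\]
is attained.
\end{theorem}

The proof runs as follows. A convex problem on $S_x$, related to \eqref{beta}, produces a logarithmic profile $G$ and a fundamental solution of $D_x^*$. Pairing $D\sigma$ with that solution shows that if a mean value of $\sigma$ is nearly as large as possible, then a multiple of $\sigma$ is close to $G$ on a long neck. Counting the places and scales at which this can happen gives the inequality. If a maximizing sequence concentrates, we cut out the middle of its neck and glue the two ends, leaving a neck of logarithmic length about $N$. For a suitable cut the loss is $O(N^{-\gamma})$ with $\gamma>\min\{1,q-1\}$. The functional gains at least $c(N^{-1}+N^{1-q})$, so the new section exceeds the supremum.

Comparing the supremum with concentrating sequences is the idea of Carleson and Chang \cite{CC}. We do not compute the concentration level, and so we need neither a classification of bubbles nor a nonlinear Green section. Our counting argument is modelled on the one-dimensional lemma of Adams \cite{A}. Stability in H\"older's inequality is used for a related purpose by Li and Sun \cite{LS}. For $p=2$ the two sources of gain are visible in known test function expansions: the exterior one in \cite{L1,DM}, and both in \cite{CD}. The choice of the cut is a form of Widman's hole filling \cite{W}.

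Section 2 fixes notation and states three routine estimates, which are proved in the Appendix. Section 3 proves the sharp inequality. Section 4 describes concentrating sequences, Section 5 shortens their necks, and Section 6 completes the proofs.

\section{\bf Preliminaries}

We prove Theorems \ref{main} and \ref{dir} together. In the first case let $\Omega=M$ and $\cV=H_1$. In the second let $\cV=W_0^{m,p}(\Omega,E)$, with sections extended by zero. In both, $\cH=\{\sigma\in\cV:\|D\sigma\|_p=1\}$, and $\beta$ is given by \eqref{beta} with $x\in\Omega$.

The quantity $\beta|\sigma|^q/\|D\sigma\|_p^q$ is unchanged when $g$ or $D$ is multiplied by a positive constant, the bundle metrics being kept fixed. We may therefore assume that the injectivity radius exceeds $2$.

Fix auxiliary metric connections $\bar\nabla$ on $E$ and $F$. Around $x\in M$ we use normal coordinates $y$, and we trivialize the bundles by parallel transport along rays. Put $\tilde D=(\det g)^{1/(2p)}D$, so that $|Dw|^pdV_g=|\tilde Dw|^pdy$. The constants $c,C>0$ never depend on $x$ or on the scales considered.

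For integers $i$ let
\[
B_i=B_i(x)=\{|y|<e^{-i}\},\qquad A_i=B_{i-1}\setminus B_i,\qquad \chi_i(y)=\chi(e^iy).
\]
Here $\chi\in C_c^\infty(\{|y|<e\})$ is fixed and equals $1$ near $\{|y|\le1\}$. A point $x$ and an integer $t\geq 1$ determine the partition
\[
U_0=M\setminus B_0,\qquad U_i=A_i\quad(1\le i\le t),\qquad U_{t+1}=B_t .
\]
If $U$ is one of the sets $A_i$ or $B_i$, with outer radius $\rho$, let $w_U$ be the mean of $w$ over $U$ with respect to $dy$, and put
\[
[w]_U=\sum_{l=1}^m\rho^{\,l-m}\|\partial^lw\|_{L^p(U)} .
\]
This seminorm is invariant under dilations, as is $\int|D_xw|^pdy$. The inequalities of Poincar\'e, Sobolev and Trudinger (the last without the sharp constant; see \cite{T,Str}) give
\begin{equation}\label{poin}
\begin{gathered}
\rho^{-m}\|w-w_U\|_{L^p(U)}+\rho^{-1}\|w-w_U\|_{L^n(U)}+\|\partial w\|_{L^n(U)}\le C[w]_U,\\
\int_U\exp\big(c|w-w_U|^q/[w]_U^q\big)dy\le C|U|.
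\end{gathered}
\end{equation}
Poincar\'e's inequality on two adjacent pieces gives, for $i\ge 1$,
\begin{equation}\label{means}
|w_{U_i}-w_{U_{i+1}}|\le C\big([w]_{U_i}+[w]_{U_{i+1}}\big),\qquad
|w_{U_i}|\le C\|w\|_{L^1(A_1)}+C\sum_{l=1}^i[w]_{U_l}.
\end{equation}
The leading coefficients of $\tilde D-D_x$ are $O(|y|)$ and the others are bounded. Hence
\begin{equation}\label{freeze}
\|(\tilde D-D_x)w\|_{L^p(U_i)}\le Ce^{-i}\big([w]_{U_i}+|w_{U_i}|\big),\qquad 1\le i\le t+1 .
\end{equation}

\begin{lemma}\label{lin}
Let $w\in\cV$ and $f_l=\|Dw\|_{L^p(U_l)}$. Then $\|w\|_{W^{m,p}}\le C\|Dw\|_p$, and
\[
\|w\|_{L^1(M)}\le C\sum_{l=0}^{t+1}e^{-l}f_l,\qquad
[w]_{U_i}\le C\sum_{l=0}^{t+1}e^{-|i-l|}f_l\quad(1\le i\le t+1).
\]
\end{lemma}

\begin{lemma}\label{flat}
If $v\in W^{m,1}(\R^n,E_x)\cap W^{m,p}_{loc}(\R^n\setminus\{0\},E_x)$ has compact support, then
\[
[v]_{A_i}\le C\sum_{l\in\mathbb Z}e^{-|i-l|}\|D_xv\|_{L^p(A_l)} .
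\]
\end{lemma}

The remainder in Young's inequality is denoted by
\[
\cB(a,X)=\frac{|a|^p}p-\lan a,X\ran+\frac{|X|^q}q\ge0 .
\]
It satisfies
\begin{equation}\label{young}
|a|^p\le C\big(\cB(a,X)+|X|^q\big),\qquad |X|^q\le C\big(\cB(a,X)+|a|^p\big).
\end{equation}
Finally, put $r=\max\{2,p\}$ and $\vartheta=\min\{2,p\}/r$.

\begin{lemma}\label{breg}
Let $\|b\|_p,\|h\|_p\le K$ on some measure space, and let $X=|b|^{p-2}b$. Then
\[
c_K\|h\|_p^{r}\le\int\cB(b+h,X)\le C_K\|h\|_p^{r\vartheta}.
\]
\end{lemma}

\section{\bf The best constants}

Let $\mathcal L_x$ be the space of maps $G(y)=-\xi\log|y|+\phi(y/|y|)$ with $\xi=\xi(G)\in E_x$ and $\phi\in W^{m,p}(S_x,E_x)$. We fix the additive constant by requiring $G_{A_1}=\xi$, so that $G_{A_i}=i\xi$ for all $i$. Put
\[
\|G\|=\|D_xG\|_{L^p(S_x)}=\|D_xG\|_{L^p(A_i)} .
\]
Since $m<n$, we have $G\in W^{m,1}_{loc}(\R^n)$. Apply Lemma \ref{flat} to $\chi_lG$ and let $l\to-\infty$. The annulus $A_l$ contributes $O(|l|e^{-|l|})$, so
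\begin{equation}\label{coer}
[G]_{A_i}\le C\|G\|,\qquad |\xi|=|G_{A_2}-G_{A_1}|\le C\|G\| .
\end{equation}
Thus $\beta>0$. Moreover $(\mathcal L_x,\|\cdot\|)$ is isomorphic to a closed subspace of $W^{m,p}(A_1)$, and so is reflexive.

From now on we multiply $D$ by a constant so that
\[
\beta=n .
\]
Then $|\xi(G)|\le\|G\|$ for $x\in\Omega$ and $G\in\mathcal L_x$. We write
\[
J(\sigma)=\int_\Omega e^{n|\sigma|^q}dV_g,\qquad S=\sup_{\cH}J .
\]

\begin{lemma}\label{sharp}
If $\alpha>n$, then $\sup_{\cH}\int_\Omega e^{\alpha|\sigma|^q}dV_g=\infty$.
\end{lemma}

\begin{proof}
Choose $x\in\Omega$ and $G\in\mathcal L_x$ with $|\xi|=1$ and $\alpha\|G\|^{-q}>n$. Fix $i\geq1$ with $\overline{B_{i-1}}\subset\Omega$. For large $t$ let
\[
w=\chi_i\big(t\xi+(1-\chi_t)(G-t\xi)\big).
\]
Then $w=t\xi$ on $B_t$ and $\|w\|_1=O(1)$. By \eqref{freeze} and \eqref{coer}, $\|Dw\|_p^p=t\|G\|^p+O(1)$. In the closed case we subtract the projection of $w$ onto $H_0$, which is uniformly bounded. After normalization, the integral over $B_t$ is at least $\exp(\alpha\|G\|^{-q}t-nt-O(1))$, which tends to infinity.
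\end{proof}

\begin{lemma}\label{cell}
For $x\in\Omega$ and a unit vector $\tau\in E_x$ there is $G\in\mathcal L_x$ such that, with $X=|D_xG|^{p-2}D_xG$,
\begin{equation}\label{Lambda}
\Lambda:=\lan\xi(G),\tau\ran=\int_{A_i}|D_xG|^pdy=\int_{A_i}|X|^qdy\in[c,1].
\end{equation}
Moreover, for every compactly supported $z\in W^{m,p}(\R^n,E_x)$ that is constant near $0$,
\begin{equation}\label{fund}
\int_{\R^n}\lan X,D_xz\ran dy=\lan z(0),\tau\ran .
\end{equation}
\end{lemma}

\begin{proof}
Let $G$ minimize the convex coercive functional $\frac1p\|G\|^p-\lan\xi(G),\tau\ran$ on $\mathcal L_x$. Then
\begin{equation}\label{EL}
\int_{S_x}\lan X,D_xG'\ran=\lan\xi(G'),\tau\ran\qquad(G'\in\mathcal L_x).
\end{equation}
Taking $G'=G$ gives the equalities in \eqref{Lambda}. Since $\Lambda\le|\xi|\le\Lambda^{1/p}$, we have $\Lambda\le1$. The minimum equals $-\Lambda/q$, and comparison with a small multiple of $-\tau\log|y|+\mathrm{const}$ gives $\Lambda\ge c$.

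By mollification it suffices to prove \eqref{fund} for smooth $z$. Put
\[
G'(y)=\int_0^\infty\big(z(sy)-z(0)1_{\{s<1\}}\big)\frac{ds}s .
\]
Then $G'(\rho y)=G'(y)-z(0)\log\rho$. So, up to a constant, $G'\in\mathcal L_x$ and $\xi(G')=z(0)$. On $S_x$ we have $D_xG'(\theta)=\int_0^\infty s^{m-1}(D_xz)(s\theta)ds$. As $X$ is homogeneous of degree $m-n$, \eqref{EL} is \eqref{fund} in polar coordinates.
\end{proof}

Let $\sigma\in\cH$, $x\in\Omega$, and let $t\ge1$ be an integer. To these data we attach the following objects. Put $w=t^{1/p}\sigma$, and choose a unit vector $\tau$ with $w_{B_t}=|w_{B_t}|\tau$. Take $G,X,\Lambda$ from Lemma \ref{cell}. Set $f_i=\|Dw\|_{L^p(U_i)}$ and
\[
e_i=\int_{A_i}\cB(\tilde Dw,X)dy\quad(1\le i\le t),\qquad e_0=\frac{f_0^p}p,\qquad e_{t+1}=\frac{f_{t+1}^p}p .
\]
By \eqref{young} and \eqref{Lambda},
\begin{equation}\label{fe}
f_i^p\le C(1+e_i)\quad(0\le i\le t+1),\qquad f_i^p\ge c-Ce_i\quad(1\le i\le t).
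\end{equation}

\begin{lemma}\label{def}
There is a constant $C_0\geq1$ such that
\begin{equation}\label{deficit}
1+\frac12\sum_{i=0}^{t+1}e_i+\frac tq(1-\Lambda)\le\lambda(x,t):=C_0+t-t^{1/p}|\sigma_{B_t(x)}| .
\end{equation}
\end{lemma}

\begin{proof}
Let $Y=\sum_{i=1}^t\int_{A_i}\lan X,\tilde Dw\ran dy$. Since $\|Dw\|_p^p=t$,
\[
\sum_{i=0}^{t+1}e_i+\frac tq(1-\Lambda)=t-Y .
\]
Apply \eqref{fund} to $z=\chi_1\big(w_{B_t}+(1-\chi_{t+1})(w-w_{B_t})\big)$. This map equals $w$ on $A_2,\dots,A_t$ and equals $w_{B_t}$ on $B_{t+1}$. Using \eqref{poin} and \eqref{freeze}, and then \eqref{means} and Lemma \ref{lin}, we get
\begin{align*}
\big||w_{B_t}|-Y\big|&\le C[w]_{B_t}+C\sum_{i=1}^te^{-i}\big([w]_{A_i}+|w_{A_i}|\big)\\
&\le C\sum_{l=0}^{t+1}\big(e^{-l/2}+e^{-(t-l)}\big)f_l .
\end{align*}
The weights have bounded sum, and $f_l\le C(1+e_l)^{1/p}$ with $p>1$. So the last expression is at most $C+\frac12\sum e_l$, and \eqref{deficit} follows.
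\end{proof}

The next lemma says that $\lambda(x,t)$ can be small at essentially one place and one small scale only.

\begin{lemma}\label{two}
Suppose that $\lambda(x,t)\le\lambda$, $\lambda(x',t')\le\lambda$ and $t\le t'$. Then either $t\le C\lambda$, or
\[
t'-t\le C\lambda\quad\text{and}\quad d(x,x')\le e^{C\lambda-t}.
\]
\end{lemma}

\begin{proof}
Note that $\lambda\geq1$. Let $d=d(x,x')$, and let $s\geq0$ be the least integer with $e^{-s}\le\max\{e^{-t},d/2\}$. Then $s\le t$ and $d\le Ce^{-s}$.

On the ball $B'=B_s(x')$, the distance to $x$ either stays in $[d/2,3d/2]$ or stays below $3e^{-t}$. So $B'$ meets a bounded number of pieces of the partition of $(x,t)$. It also contains $t'-s$ annuli of the partition of $(x',t')$. By \eqref{fe} and \eqref{deficit},
\[
t\int_{B'}|D\sigma|^pdV_g\le C\lambda,\qquad t'\int_{B'}|D\sigma|^pdV_g\ge c(t'-s)-C\lambda .
\]
Hence $t'-s\le C_1\lambda t'/t$. If $t\ge2C_1\lambda$, then $t'-t\le t'-s\le t'/2$. Thus $t'\le2t$ and $t'-s\le2C_1\lambda$. Both conclusions follow, because $s\le t\le t'$.
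\end{proof}

After increasing $C$, we obtain two consequences:
\begin{itemize}
\item[(a)] for each $t$, the set $\{x\in\Omega:\lambda(x,t)\le\lambda\}$ has diameter at most $e^{C\lambda-t}$;
\item[(b)] this set is nonempty for at most $C\lambda$ values of $t$.
\end{itemize}
Let $Z_t=\{x\in\Omega:t\le|\sigma(x)|^q<t+1\}$.

\begin{proposition}\label{ineq}
We have $S<\infty$. Moreover, for all $\sigma\in\cH$ and $\lambda\ge1$,
\begin{equation}\label{tight}
\sum_{t\ge1}\int_{\{x\in Z_t:\ \lambda(x,t)>\lambda\}}e^{n|\sigma|^q}dV_g\le\frac C\lambda .
\end{equation}
\end{proposition}

\begin{proof}
For $\lambda\geq1$ let $Z_{t,\lambda}=\{x\in Z_t:\lambda/2<\lambda(x,t)\le\lambda\}$. We claim that
\begin{equation}\label{level}
|Z_{t,\lambda}|\le Ce^{-nt}\lambda^{-2}.
\end{equation}
Together with (b), this gives $\sum_t\int_{Z_{t,\lambda}}e^{n|\sigma|^q}dV_g\le C/\lambda$. Both assertions then follow by summing over dyadic values of $\lambda$.

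For $\lambda\le4C_0$, \eqref{level} follows from (a). Let $\lambda>4C_0$ and $w=t^{1/p}\sigma$. On $Z_{t,\lambda}$ we have $|w(x)|\ge t$ and $|w_{B_t(x)}|\le t-\lambda/4$. Integration along the geodesics from $x$ therefore gives, for almost every $x\in Z_{t,\lambda}$,
\begin{equation}\label{pot}
\frac\lambda4\le|w(x)-w_{B_t(x)}|\le C\int_{B_t(x)}d(x,z)^{1-n}|\bar\nabla w(z)|\,dV_g(z).
\end{equation}

Let $O$ be the union of the balls $B_t(x)$, $x\in Z_{t,\lambda}$. We show that
\begin{equation}\label{grad}
\|\bar\nabla w\|_{L^n(O)}\le C\lambda^{1/p}.
\end{equation}
If $t\le C\lambda$, this follows from $\|w\|_{W^{1,n}}\le C\|w\|_{W^{m,p}}\le Ct^{1/p}$. Otherwise fix $x_*\in Z_{t,\lambda}$. By (a), $O\subset B_s(x_*)$ for an integer $s\in[1,t]$ with $t-s\le C\lambda$. By \eqref{fe} and \eqref{deficit} at $(x_*,t)$, the $L^p$ norm of $Dw$ is at most $C\lambda^{1/p}$ on each piece of the partition of $(x_*,s)$. Lemma \ref{lin} and \eqref{means} give $[w]_{B_s}\le C\lambda^{1/p}$ and $|w_{B_s}|\le Cs\lambda^{1/p}$. Since $|\bar\nabla w|\le C(|\partial w|+|w|)$, \eqref{poin} yields \eqref{grad}.

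Let $\nu=\max\{n,2q\}$. By Young's inequality for integral operators, the kernel $d^{1-n}1_{\{d<e^{-t}\}}$ maps $L^n$ to $L^\nu$ with norm at most $Ce^{-nt/\nu}$. Chebyshev's inequality, \eqref{pot} and \eqref{grad} now give
\[
|Z_{t,\lambda}|\le C\lambda^{-\nu}e^{-nt}\lambda^{\nu/p}=Ce^{-nt}\lambda^{-\nu/q},
\]
which proves \eqref{level}.
\end{proof}

\section{\bf Blowing up analysis}

Let $\sigma_k\in\cH$ with $J(\sigma_k)\to S$, and let $\lambda_k(x,t)$ be the function \eqref{deficit} of $\sigma_k$.

\begin{lemma}\label{alt}
After passing to a subsequence, either $\sigma_k$ converges in $W^{m,p}$ to a maximizer, or there are $\lambda_0$, points $x_k\in\Omega$ and integers $t_k$ with
\begin{equation}\label{blow}
t_k\to\infty,\qquad\lambda_k(x_k,t_k)\le\lambda_0 .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that no subsequence satisfies \eqref{blow}. In view of (b), for each $\lambda$ there is then a $T$ such that $\lambda_k(x,t)>\lambda$ for all $k$, $x$ and $t\ge T$. By \eqref{tight}, the functions $e^{n|\sigma_k|^q}$ are uniformly integrable.

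A subsequence converges weakly and almost everywhere to some $\sigma_0\in\cV$, and $J(\sigma_0)=S>|\Omega|$. Thus $\sigma_0\neq0$. We must have $\|D\sigma_0\|_p=1$, since otherwise normalization would increase $J$. Uniform convexity of $L^p$ and Lemma \ref{lin} give strong convergence.
\end{proof}

We assume \eqref{blow} until a contradiction is reached in Section 6. Constants may now depend on $\lambda_0$, but not on $k$. We take $k$ large, and $o(1)$ refers to $k\to\infty$. We drop the index $k$ and use the objects $w,\tau,G,X,\Lambda,e_i,f_i$ attached to $(\sigma_k,x_k,t_k)$. On $B_0$ put
\[
\xi=\xi(G),\qquad v=w-G,\qquad\psi=\lan w,\tau\ran .
\]
By \eqref{fe}, \eqref{deficit}, Lemma \ref{lin} and \eqref{means},
\begin{equation}\label{bounds}
\begin{gathered}
\sum_{i=0}^{t+1} e_i\le C,\qquad 0\le t(1-\Lambda)\le C,\qquad |w_{B_t}-t\tau|\le C,\\
\|w\|_{L^1(M)}\le C,\qquad [w]_{U_i}\le C,\qquad|w_{U_i}|\le Ci\quad(1\le i\le t+1).
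\end{gathered}
\end{equation}
For $1\le i\le t$ define
\[
e_i'=\int_{A_i}\cB(D_xw,X)dy,\qquad
\eta_i=e^{-i}+e^{-(t-i)}+\sum_{l=1}^te^{-|i-l|}e_l' .
\]

\begin{lemma}\label{neck}
We have $\sum_{i=1}^t\eta_i\le C$. For $1\le i\le t$,
\begin{equation}\label{prof}
[v]_{A_i}^r\le C\eta_i,\qquad|\psi_{A_i}-i|\le C\min\{i,\,t+1-i\}^{1-1/r}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{freeze} and \eqref{bounds}, $|e_i'-e_i|\le Cie^{-i}$. This gives the first assertion.

The numbers $h_l=\|D_x(\chi_1v)\|_{L^p(A_l)}$ vanish for $l\le0$ and are bounded for $l\geq1$. For $2\le l\le t$, Lemma \ref{breg} gives $h_l^r\le Ce_l'$. By Lemma \ref{flat} and H\"older's inequality, for $i\geq2$,
\[
[v]_{A_i}^r\le C\sum_le^{-|i-l|}h_l^r\le C\eta_i .
\]
For $i=1$ the bound holds because $\eta_1\ge e^{-1}$.

It follows from \eqref{means} and H\"older's inequality that $|v_{A_i}-v_{A_l}|\le C|i-l|^{1-1/r}$. Also
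\[
\psi_{A_i}-i=\lan v_{A_i},\tau\ran-i(1-\Lambda)=\lan v_{A_i},\tau\ran+O(1).
\]
The left side is bounded for $i=1$ and for $i=t$, by \eqref{bounds} and \eqref{means}. This proves the second estimate in \eqref{prof}.
\end{proof}

By \eqref{poin} and \eqref{bounds}, for $1\le i\le t+1$ and $K>0$,
\begin{equation}\label{cheb}
\big|\{y\in U_i:|\psi-\psi_{U_i}|\ge K\}\big|\le CK^{-1}|U_i| .
\end{equation}

\begin{lemma}\label{inside}
There is $i_0$, independent of $k$, with $\overline{B_{i_0}}\subset\Omega$ and $\int_{A_{i_0}}|w|^qdV_g\ge c$.
\end{lemma}

\begin{proof}
Let $i$ be large and fixed. By \eqref{prof} and \eqref{bounds}, $\psi_{U_l}\ge i/2$ for $i<l\le t+1$. By \eqref{cheb}, the set $\{|w|<1\}$ occupies at most a fraction $C/i$ of each such $U_l$, and hence of $B_i$.

If $\partial\Omega$ came within distance $e^{-i}/2$ of $x$, the Lipschitz condition would give $|B_i\setminus\Omega|\ge c|B_i|$. Since $w=0$ outside $\Omega$, this is impossible for large $i$. Take $i_0=i+1$.
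\end{proof}

We now replace $|\sigma|^q$ by its linearization at the level $t$. On $B_0$ put
\[
\Phi=\exp\big(nq(\psi-t/p)\big).
\]

\begin{proposition}\label{mass}
For each fixed integer $L\ge1$,
\[
\liminf_{k\to\infty}\int_{B_{t-L}}\Phi\,dy\ge S-|\Omega|-Ce^{-cL},
\]
where $c$ and $C$ do not depend on $L$.
\end{proposition}

\begin{proof}
By \eqref{poin}, \eqref{bounds} and \eqref{prof}, for $0\le l<t$,
\begin{equation}\label{tail}
\int_{A_{t-l}}\Phi\,dy\le C\exp\big(-n(q-1)l+C(1+l)^{1-1/r}\big)\le Ce^{-cl}.
\end{equation}

Fix $\lambda\ge\lambda_0$, and consider $x'\in Z_{t'}$ with $\lambda(x',t')\le\lambda$. For large $k$, Lemma \ref{two} shows that either $t'\le C\lambda$ or $x'\in B_{t-L'}$, where $L'\geq L$ is independent of $k$. By \eqref{bounds}, $\sigma\to0$ in $L^1$. So the integral of $e^{n|\sigma|^q}$ over $\Omega\cap\{|\sigma|^q\le C\lambda+1\}$ is at most $|\Omega|+o(1)$. With \eqref{tight} we obtain
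\begin{equation}\label{split}
S\le|\Omega|+\int_{B_{t-L'}}e^{n|\sigma|^q}dV_g+\frac C\lambda+o(1).
\end{equation}

The maps $W(y)=w(e^{-t}y)-t\tau$ are bounded in $W^{m,p}(\{|y|<e^{L'}\})$. At the point $e^{-t}y$,
\[
|\sigma|^q-t=t\big(|\tau+W/t|^q-1\big),\qquad q(\psi-t/p)-t=q\lan W,\tau\ran .
\]
The difference of these two functions tends to $0$ uniformly on each set $\{|W|\le R\}$. Both are at most $C|W|+Ct^{1-q}|W|^q$. By \eqref{poin}, the exponentials of $n$ times these functions are therefore bounded in $L^2(\{|y|<e^{L'}\})$. Hence
\[
\int_{B_{t-L'}}e^{n|\sigma|^q}dV_g=\int_{B_{t-L'}}\Phi\,dy+o(1).
\]
Insert this in \eqref{split} and use \eqref{tail} on $B_{t-L'}\setminus B_{t-L}$. Then let $k\to\infty$, and afterwards $\lambda\to\infty$.
\end{proof}

\section{\bf Shortening the neck}

Put $\gamma_0=\min\{1,q-1\}$. We have $\gamma_0(1-\vartheta)<\vartheta$. Indeed, for $p\ge2$ this reads $(p-2)/(p-1)<2$, and for $p<2$ it reads $1-p/2<p/2$. Fix $\gamma$ with
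\begin{equation}\label{gamma}
\gamma>\gamma_0,\qquad\gamma(1-\vartheta)<\vartheta .
\end{equation}

Let $N$ be a large integer and take $k$ so large that $t>4N$. Constants do not depend on $N$. For $N\le j\le2N$ put $j'=t+1-j$ and
\[
z=\chi_j(v-v_{A_j})-\chi_{j'}(v-v_{A_{j'}}),\qquad\hat w=w-z .
\]
Then $z$ is supported in $B_{j-1}$ and is constant on $B_{j'}$. On a neighbourhood of the closure of $B_j\setminus B_{t-j}$ we have $\hat w=G+v_{A_j}$, and so $\cB(D_x\hat w,X)=0$ there. The net cost of this modification is
\[
\varepsilon_j=\int_{A_j\cup A_{j'}}\cB(D_x\hat w,X)dy-\sum_{i=j}^{j'}e_i' .
\]

\begin{lemma}\label{hole}
If $N$ is large, independently of $k$, then $\varepsilon_j\le N^{-\gamma}$ for some $j\in[N,2N]$.
\end{lemma}

\begin{proof}
Let $\mu_i=\eta_i+\eta_{t+1-i}$. For $i=j$ and $i=j'$, \eqref{poin} gives $\|D_x(\hat w-G)\|_{L^p(A_i)}\le C[v]_{A_i}$. By Lemmas \ref{breg} and \ref{neck}, the integral in $\varepsilon_j$ is at most $C\mu_j^\vartheta$. Summing the geometric series in the definition of $\eta_i$ gives
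\[
\sum_{i=j}^{2N}\mu_i\le\sum_{i=j}^{j'}\eta_i\le C\sum_{i=j}^{j'}e_i'+C\mu_j .
\]
Since $\mu_j\le C$ and $\vartheta\le1$, it follows that
\[
\varepsilon_j\le C\mu_j^\vartheta-c\sum_{i=j}^{2N}\mu_i .
\]

Suppose that $\varepsilon_j>N^{-\gamma}$ for all $j\in[N,2N]$. Then $T_j=N^{-\gamma}+\sum_{i=j}^{2N}\mu_i$ satisfies $T_j\le C\mu_j^\vartheta$. With $\gamma'=\gamma(1-\vartheta)/\vartheta<1$, we get
\[
T_j-T_{j+1}=\mu_j\ge cT_j^{1/\vartheta}\ge cN^{-\gamma'}T_j .
\]
As $T_N\le C$, this gives $N^{-\gamma}=T_{2N+1}\le C\exp(-cN^{1-\gamma'})$, which is false for large $N$.
\end{proof}

Fix such a $j$, which may depend on $k$, and let $\ell=t-2j$. We remove the $\ell$ annuli between $A_j$ and $A_{j'}$.

\begin{proposition}\label{surg}
For large $N$ there are $w^*\in\cV$ and a number $\delta\ge-N^{-\gamma}$ with the following properties. If $P=\|Dw^*\|_p^p$, then
\begin{equation}\label{s1}
2\le P\le CN,\qquad\int_{A_{i_0}}|w^*|^qdV_g\ge c .
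\end{equation}
Uniformly for $y\in B_{j+1}$,
\begin{equation}\label{s2}
\lan w^*(y),\tau\ran-\frac Pp=\psi(e^{-\ell}y)-\frac tp-\frac\ell q+\delta+O(Ne^{-N}).
\end{equation}
\end{proposition}

\begin{proof}
Define
\[
\tilde w=\hat w\quad\text{on }M\setminus B_j,\qquad\tilde w(y)=\hat w(e^{-\ell}y)-\ell\xi\quad\text{on }B_j .
\]
Since $G(e^{-\ell}y)=G(y)+\ell\xi$, both expressions equal $G+v_{A_j}$ near $\partial B_j$. So $\tilde w\in W^{m,p}(M,E)$. With $\kappa=\lan z(0),\tau\ran$,
\begin{equation}\label{val}
\lan\tilde w(y),\tau\ran=\psi(e^{-\ell}y)-\kappa-\ell\Lambda\qquad(y\in B_{j+1}).
\end{equation}

Let $I(u)=\frac1p\int_{B_{j-1}}|D_xu|^pdy$. By the definition of $\cB$ and by \eqref{fund},
\[
I(\hat w)-I(w)=\varepsilon_j-\int\lan X,D_xz\ran dy=\varepsilon_j-\kappa .
\]
Each removed annulus contributes $\Lambda/p$ to $I(\hat w)$. By dilation invariance, $I(\tilde w)=I(\hat w)-\ell\Lambda/p$.

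On the partition of $(x,2j)$ we have $[\tilde w]_{U_i}\le C$, by \eqref{bounds}, \eqref{coer} and dilation invariance. Hence $|\tilde w_{U_i}|\le Ci$ by \eqref{means}. So \eqref{freeze} shows, for both $u=w$ and $u=\tilde w$, that
\[
\frac1p\int_{B_{j-1}}|Du|^pdV_g=I(u)+O\Big(\sum_{i\ge j}ie^{-i}\Big)=I(u)+O(Ne^{-N}).
\]
The two sections agree outside $B_{j-1}$. Therefore
\begin{equation}\label{en}
\frac1p\|D\tilde w\|_p^p=\frac tp+\varepsilon_j-\kappa-\frac{\ell\Lambda}p+O(Ne^{-N}).
\end{equation}
The same bounds give $\|D\tilde w\|_p^p\le CN$ and $\|\tilde w-w\|_1\le CNe^{-N}$. By \eqref{fe},
\[
\|D\tilde w\|_p^p\ge\sum_{1\le i<j}f_i^p\ge cN-C\ge2 .
\]

In the Dirichlet case $\tilde w-w$ has compact support in $\Omega$, by Lemma \ref{inside}, and we take $w^*=\tilde w$. In the closed case we obtain $w^*$ by subtracting from $\tilde w$ its projection onto $H_0$. Since $w\perp H_0$, this projection is uniformly $O(Ne^{-N})$. In both cases $Dw^*=D\tilde w$, and \eqref{s1} follows from the bounds above and Lemma \ref{inside}.

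Finally subtract \eqref{en} from \eqref{val}. The term $\kappa$ cancels, and we obtain \eqref{s2} with $\delta=\ell(1-\Lambda)/q-\varepsilon_j\ge-N^{-\gamma}$.
\end{proof}

\section{\bf The proofs of the main results}

\begin{proof}[Proof of Theorems \ref{main} and \ref{dir}]
The inequality and its sharpness are Proposition \ref{ineq} and Lemma \ref{sharp}. By Lemma \ref{alt}, it remains to exclude \eqref{blow}. Assume that it holds, and take $w^*$ from Proposition \ref{surg}. Put $\sigma^*=P^{-1/p}w^*\in\cH$ and $\psi^*=\lan w^*,\tau\ran$.

Outside $B_{j+1}$ we use $e^s\ge1+s$ and \eqref{s1}:
\begin{equation}\label{out}
\int_{\Omega\setminus B_{j+1}}e^{n|\sigma^*|^q}dV_g\ge|\Omega|-Ce^{-nN}+cN^{1-q}.
\end{equation}

On $B_{j+1}$ we write
\[
|\sigma^*|^q\ge P^{1-q}|\psi^*|^q=q\Big(\psi^*-\frac Pp\Big)+R(\psi^*),
\]
where $R(s)=P^{1-q}|s|^q-qs+(q-1)P$. The function $R$ is convex, $R(P)=R'(P)=0$, and $R''\ge c/P$ on $[P-1,P+1]$. Hence $R\ge0$ everywhere, and $R(s)\ge c/N$ when $|s-P|\ge1$. By \eqref{s2},
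\begin{equation}\label{point}
e^{n|\sigma^*(y)|^q}\ge(1-CN^{-\gamma})\,e^{-n\ell}\,\Phi(e^{-\ell}y)\,\big(1+R(\psi^*(y))\big).
\end{equation}

We next find a set of definite $\Phi$-mass on which $R\ge c/N$. By \eqref{prof} and \eqref{cheb}, there are an integer $l_0$, independent of $k$ and $N$, and sets $V_0\subset A_t$, $V_1\subset A_{t-l_0}$, each filling at least half of its annulus, such that
\[
\inf_{V_0}\psi\ge\sup_{V_1}\psi+3,\qquad\psi\ge t-C\quad\text{on }V_0\cup V_1 .
\]
In particular $\int_{V_i}\Phi\,dy\ge c$ for $i=0,1$. For $N>l_0+2$, both $e^\ell V_0$ and $e^\ell V_1$ lie in $B_{j+1}$. By \eqref{s2}, the values of $\psi^*$ on the first set exceed those on the second by at least $2$. So $|\psi^*-P|\ge1$ throughout one of these two sets.

Integrate \eqref{point} over $B_{j+1}$. There $dV_g=(1+O(e^{-N}))dy$, and $e^{-\ell}B_{j+1}=B_{t-j+1}\supset B_{t-N+1}$. Proposition \ref{mass} gives
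\begin{equation}\label{in}
\begin{aligned}
\int_{B_{j+1}}e^{n|\sigma^*|^q}dV_g&\ge(1-CN^{-\gamma})\Big(\int_{B_{t-N+1}}\Phi\,dy+\frac cN\Big)\\
&\ge S-|\Omega|+\frac cN-CN^{-\gamma}-o(1).
\end{aligned}
\end{equation}
Add \eqref{out} and \eqref{in}, use $J(\sigma^*)\le S$, and let $k\to\infty$ with $N$ fixed. We find
\[
0\ge cN^{-\gamma_0}-CN^{-\gamma}
\]
for every large $N$. This contradicts \eqref{gamma}.

For the last statement of Theorem \ref{dir}, place $\Omega$ in a large flat torus and take $D=D_m$ on the trivial line bundle. Its kernel consists of the constants, and $\beta=\beta(n,m)$ by the computation below.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conn}]
Whatever the connection, $(D_m)_x$ is, up to sign, the Euclidean operator $\Delta^{m/2}$ or $\partial\Delta^{(m-1)/2}$ acting on each component. So $D_m$ is elliptic. The norm in \eqref{beta} is convex in $\phi$ and invariant under rotations of $y$. Averaging over $O(n)$ shows that a constant $\phi$ is optimal. Hence $\beta(D_m)=\frac n\omega(\omega\kappa_m)^q$, where $\kappa_m$ is the length of $\Delta^{m/2}\log|y|$, or of $\partial\Delta^{(m-1)/2}\log|y|$, at $|y|=1$. Direct differentiation gives
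\[
\kappa_1=1,\qquad\kappa_{2l}=2^{l-1}(l-1)!\prod_{i=1}^l(n-2i),\qquad\kappa_{2l+1}=2l\,\kappa_{2l}.
\]
With $\omega=2\pi^{n/2}/\Gamma(n/2)$, this yields $\beta(n,m)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dirac}]
Write $a(\theta)=\sum\theta_ia_i$. On $S_x$ we have $D_x(\xi\log|y|)=a(\theta)\xi$, a vector of length one. If $\phi$ is homogeneous of degree $0$, integration by parts on the sphere gives $\int_{S_x}\theta_l\,\partial_i\phi=\int_{S_x}(n\theta_i\theta_l-\delta_{il})\phi$. Hence
\[
\int_{S_x}\lan a(\theta)\xi,D_x\phi\ran=\int_{S_x}\Big(n\lan a(\theta)\xi,a(\theta)\phi\ran-\sum_i\lan a_i\xi,a_i\phi\ran\Big)=0,
\]
because $a(\theta)$ and the $a_i$ are isometries. By convexity $\phi=0$ is optimal in \eqref{beta}, and $\beta(D)=n\omega^{q/p}=n\omega^{1/(n-1)}$.
\end{proof}

\section{\bf Appendix}

We use the following standard facts (see \cite[Chapter VI]{St}). A classical pseudodifferential operator $K$ of order $-m$ on $M$ maps $L^p$ to $W^{m,p}$. If $0<m<n$, its kernel is integrable, is smooth off the diagonal, and satisfies
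\begin{equation}\label{ker}
|\partial_z^sK(z,z')|\le C_s\,d(z,z')^{m-n-s},\qquad s\ge0 .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lin}]
The operator $D^*D$ is elliptic and self-adjoint, with kernel $H_0$. Let $(D^*D)^{-1}$ be its Green operator and $\Pi$ the orthogonal projection onto $H_0$. Then $K_0=(D^*D)^{-1}D^*$ has order $-m$, and $K_0D=1-\Pi$. In the closed case put $K=K_0$.

In the Dirichlet case let $\zeta_i$ be a basis of $H_0$. By hypothesis there are smooth sections $\zeta_i^*$, supported in $M\setminus\overline\Omega$, with $\lan\zeta_i,\zeta_l^*\ran_{L^2}=\delta_{il}$. The operator $Qw=\sum\lan w,\zeta_i^*\ran_{L^2}\zeta_i$ is smoothing, vanishes on $\cV$, and is the identity on $H_0$. Put $K=(1-Q)K_0$.

In both cases $w=KDw$ on $\cV$. This gives $\|w\|_{W^{m,p}}\le C\|Dw\|_p$. By H\"older's inequality,
\[
\|Dw\|_{L^1(U_l)}\le Ce^{-(n-m)l}f_l,
\]
and the $L^1$ estimate follows from \eqref{ker}.

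Write $w=\sum_lw_l$ with $w_l=K(1_{U_l}Dw)$, and let $1\le s\le m$. If $|i-l|\ge2$, the distance between $U_i$ and $U_l$ is at least $ce^{-\min\{i,l\}}$. So \eqref{ker} gives
\[
e^{(m-s)i}\|\partial^sw_l\|_{L^p(U_i)}\le
\begin{cases}
Ce^{-s(i-l)}f_l,& l\le i-2,\\
Ce^{-(n-m)(l-i)}f_l,& l\ge i+2.
\end{cases}
\]
If $|i-l|\le1$, the left side is at most $Cf_l$. For $s=m$ this is the boundedness of $K:L^p\to W^{m,p}$. For $s<m$ it follows from \eqref{ker} and Schur's test, since $U_i\cup U_l$ has diameter at most $Ce^{-i}$. Summing over $l$ and $s$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{flat}]
Let $a$ be the symbol of $D_x$. The multiplier $(a^*a)^{-1}a^*$ is smooth away from $0$ and homogeneous of degree $-m>-n$. Its inverse Fourier transform $K_x$ is smooth away from $0$ and homogeneous of degree $m-n$, so it satisfies \eqref{ker}. By Mikhlin's theorem, $f\mapsto\partial^m(K_x*f)$ is bounded on $L^p$. These bounds are uniform in $x$. We have $v=K_x*D_xv=\sum_lK_x*(1_{A_l}D_xv)$ in $L^1_{loc}$, and each term is estimated as in the preceding proof.
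\end{proof}

\begin{proof}[Proof of Lemma \ref{breg}]
The quantity $\cB(b+h,X)$ is the first order Taylor remainder of $|\cdot|^p/p$ at $b$. It is therefore comparable to $|h|^2\int_0^1(1-s)|b+sh|^{p-2}ds$, and hence to $\Theta=(|b|+|h|)^{p-2}|h|^2$. If $p\ge2$, H\"older's inequality gives
\[
\|h\|_p^p\le\int\Theta\le(2K)^{p-2}\|h\|_p^2 .
\]
If $p<2$, it gives
\[
(2K)^{p-2}\|h\|_p^2\le\int\Theta\le\|h\|_p^p .\qedhere
\]
\end{proof}

\end{document}
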